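\documentclass{article}

\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{The Discrepancy of Three Permutations\\ is Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the discrepancy of three permutations is NP-hard to approximate within any constant factor, and that under the Exponential Time Hypothesis the $O(\log n)$ guarantee of Bohus's 1990 algorithm is optimal up to a factor $O(\log\log n)$. The same lower bounds hold for planar point sets with respect to axis-parallel rectangles.
\end{abstract}

\section{Introduction}

A \emph{coloring} gives each element of a set system a sign $+1$ or $-1$. Its \emph{discrepancy} is the largest absolute value of the sum of the signs in a set, and the discrepancy of the system is the minimum over all colorings. Charikar, Newman, and Nikolov~\cite{CNN} proved that, for general systems of $O(n)$ sets on $n$ elements, it is NP-hard to distinguish discrepancy $0$ from discrepancy $\Omega(\sqrt n)$. Thus the existence of a perfect coloring does not help an efficient algorithm to beat the worst-case bound. We study the corresponding question for two classical structured families.

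The first family consists of the prefixes of a fixed number of permutations of an $n$-element set. Two permutations have discrepancy at most $1$, and Beck conjectured a constant bound for three~\cite{Spencer}, a statement later connected to bin packing~\cite{EPR}. Bohus~\cite{Bohus} gave a polynomial-time algorithm that finds a coloring of discrepancy $O(\log n)$ for any fixed number of permutations. Newman, Neiman, and Nikolov~\cite{NN,NNN} refuted the conjecture by showing that three permutations can have discrepancy $\Omega(\log n)$.

The second family is that of Tusn\'ady's problem. Here the elements are $n$ points in the plane and the sets are cut out by axis-parallel rectangles; we speak of \emph{rectangle discrepancy}. Its worst-case order is $\log^{3/2}n$, by results of Nikolov~\cite{Nikolov} and Wei~\cite{Wei}, and colorings of discrepancy $O(\log^2 n)$ can be found efficiently~\cite{BG}.

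These bounds leave open whether one can efficiently find a coloring that is nearly optimal \emph{for the given input}. The closest earlier work is by Bansal, Charikar, Krishnaswamy, and Li~\cite{BCKL}, who proved a hardness result for permutations in which the gap is governed by the number of permutations. To our knowledge, a constant-factor approximation had not been excluded for any fixed number of permutations, or for rectangles. We exclude it for both.

\begin{theorem}\label{thm:main}
Given a 3-CNF formula $\varphi$ with $s\ge2$ clauses and an integer $t\ge1$, one can construct in time $(st)^{O(t)}$:
\begin{enumerate}
\item[(a)] three permutations whose discrepancy is at most $2$ if $\varphi$ is satisfiable, and at least $t$ otherwise;
\item[(b)] a planar point set whose rectangle discrepancy is at most $28$ if $\varphi$ is satisfiable, and at least $t$ otherwise.
\end{enumerate}
\end{theorem}

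The constant $2$ in (a) is best possible unless $\mathrm{P}=\mathrm{NP}$. A coloring has discrepancy at most $1$ exactly when positions $2i-1$ and $2i$ of each permutation get opposite signs, so the existence of such a coloring is a bipartiteness test.

Recall that the Exponential Time Hypothesis (ETH) excludes time $2^{o(s)}$ for deciding 3-CNF formulas with $s$ clauses~\cite{IPZ}.

\begin{corollary}\label{cor:main}
Neither the discrepancy of three permutations nor rectangle discrepancy can be approximated in polynomial time within:
\begin{enumerate}
\item any constant, unless $\mathrm{P}=\mathrm{NP}$;
\item $(\log n)^{1-\varepsilon}$, for any fixed $\varepsilon\in(0,1)$, unless NP has quasi-polynomial-time algorithms;
\item $c\log n/\log\log n$, for some constant $c>0$, unless ETH fails.
\end{enumerate}
\end{corollary}

\begin{proof}
An algorithm with ratio $f(n)$ decides $\varphi$ whenever $28f(n)<t$, and we have $\log n=O(t\log(st))$. For the first item, take $t$ constant. For the second, take $t=\lceil(\log s)^{2/\varepsilon}\rceil$, so that $\log n=O(t^{1+\varepsilon/2})$ and $(\log n)^{1-\varepsilon}=o(t)$. For the third, take $t=\lceil\sqrt s\,\rceil$, so that $\log n/\log\log n=O(t)$ and the total running time is $2^{O(\sqrt s\log s)}$.
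\end{proof}

Bohus's algorithm is an $O(\log n)$-approximation, since the optimum is at least $1$. Under ETH, the approximability for every fixed number $k\ge3$ of permutations is therefore determined up to a factor $O(\log\log n)$. With a larger constant number of permutations we obtain a better trade-off.

\begin{theorem}\label{thm:many}
There are an integer $k$ and a constant $c>0$ for which it is NP-hard to distinguish $k$ permutations of discrepancy at most $2$ from $k$ permutations of discrepancy at least $c\sqrt{\log n}$. Under ETH, the discrepancy of $k$ permutations cannot be approximated in polynomial time within $c\log n/\sqrt{\log\log n}$.
\end{theorem}

Our amplification uses the recursive substitution of Newman and Nikolov~\cite{NN}, together with their idea of following a combination of several prefix sums down the recursion; see also Franks~\cite{Franks}. Their gain at each level is forced by parity, so it occurs for every coloring. We need a gadget that forces a gain when $\varphi$ is unsatisfiable and accumulates nothing otherwise. Our gadgets thread the encoding elements through long blocks, whose length outweighs the error terms. A device of this kind appears in the \textsc{MaxCut} reductions for interval graphs~\cite{ABMR} and permutation graphs~\cite{FMOS}.

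Section~\ref{sec:prelim} fixes the notation and the problem we reduce from, and Section~\ref{sec:gadget} proves the amplification lemma. The two parts of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:three} and~\ref{sec:rect}, and Theorem~\ref{thm:many} in Section~\ref{sec:many}. Section~\ref{sec:open} describes the gaps that remain.

\subsection{Preliminaries}\label{sec:prelim}

We let $[n]=\{1,\dots,n\}$, and $\mathbf 1[\cdot]$ denotes the indicator of a condition. For a function $w$ and a set $S$, we put $w(S)=\sum_{u\in S}w(u)$, and we call $S$ \emph{balanced} if $w(S)=0$.

A permutation is a linear order, written as a sequence. Juxtaposition means concatenation, and a set occurring in a sequence is listed in an arbitrary order. Given two permutations of the same set, a \emph{box} is the intersection of an interval of the first with an interval of the second. If each element is placed at the point whose coordinates are its two ranks, then the boxes are exactly the sets cut out by axis-parallel rectangles.

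A \emph{splitting instance} is a family $\mathcal C=(C_1,\dots,C_m)$ of four-element sets with union $[\nu]$. It is \emph{splittable} if some coloring balances every $C_j$. We use the following result of Guruswami; see also~\cite{CNN} and~\cite[Theorem~7.2]{BN}.

\begin{lemma}[\cite{Guruswami}]\label{lem:split}
There are constants $\Delta$ and $\rho>0$, and a polynomial-time map from 3-CNF formulas to splitting instances in which each element lies in at most $\Delta$ sets, with the following properties. If the formula is satisfiable, the instance is splittable. Otherwise, every coloring leaves at least $\rho m$ of its sets unbalanced.
\end{lemma}

From now on, $\mathcal C$ is the instance obtained from $\varphi$. By taking disjoint copies, we assume that $m\ge\max\{3,s\}$. The constants $\Delta$ and $\rho$ are needed only in Section~\ref{sec:many}.

\section{Nested gadget}\label{sec:gadget}

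A \emph{gadget} $T$ is a finite set $V$ of \emph{items}, divided into \emph{elements} and \emph{slots}, together with permutations $\pi_1,\dots,\pi_k$ of $V$, where $k\in\{2,3\}$. Its \emph{ranges} are the intervals of the permutations if $k=3$, and the boxes if $k=2$.

A \emph{weighting} is a function $w\colon V\to\mathbb Z$ that takes values $\pm1$ on the elements. It is \emph{$b$-bounded} if $|w(S)|<b$ for every range $S$. Let $P_i(z)$ be the set of items strictly before $z$ in $\pi_i$. The \emph{score} of a slot $z$ is
\begin{align}
\beta(z)&=2w(P_1(z))+2w(P_2(z))-2w(P_3(z))-w(V\setminus\{z\})&&\text{if }k=3,\label{eq:score3}\\
\beta(z)&=3w(P_1(z)\cap P_2(z))-w(P_1(z))-w(P_2(z))&&\text{if }k=2.\label{eq:score2}
\end{align}
In both cases $\beta(z)=\sum_{u}\kappa(u,z)w(u)$, where $\kappa(z,z)=0$ and, for $u\neq z$, the integer $\kappa(u,z)$ depends only on which permutations put $u$ before $z$.

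Let $T^0$ consist of a single slot. For $h\ge1$, obtain $T^h$ from $T$ by replacing every slot with a fresh copy of $T^{h-1}$. In $\pi_i$, the copy takes the place of the slot and is listed in its own $i$th order. The gadget $T^h$ has at most $|V|^h$ items.

\begin{lemma}\label{lem:nest}
Suppose that every $b$-bounded weighting of $T$ has a slot of positive score. Then every $b$-bounded weighting of $T^h$ has a slot of score at least $h$.
\end{lemma}

\begin{proof}
The case $h=0$ is trivial. Let $h\ge1$ and let $w$ be a $b$-bounded weighting of $T^h$. Define a weighting $\bar w$ of $T$ by keeping the weights of its elements and giving each slot the total weight of the copy that replaces it. Every range of $T$ expands to a range of $T^h$, so $\bar w$ is $b$-bounded. Some slot $z$ of $T$ therefore has score at least $1$ under $\bar w$.

The ranges of the copy of $T^{h-1}$ at $z$ are also ranges of $T^h$. By induction, this copy has a slot $z'$ whose score within the copy is at least $h-1$. In every permutation, an item outside the copy precedes $z'$ exactly when it precedes the whole copy. Hence the outside items contribute to the score of $z'$ precisely the score of $z$ under $\bar w$.
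\end{proof}

The difficulty in applying the lemma is that slots may carry nonzero weights, which could cancel the effect of a violated constraint. Both constructions below are designed to prevent this.

\section{Reduction to three permutations}\label{sec:three}

We first encode $\mathcal C$ by three-term arithmetic progressions. The next lemma is a variant of the hardness of discrete tomography in three directions~\cite{GGP}; we prove the form that we need. A \emph{fiber} of a map is a nonempty preimage of a single value.

\begin{lemma}\label{lem:prog}
From $\mathcal C$ one can construct in polynomial time a set $U$, a polynomially bounded integer $M$, and maps $\tau_1,\tau_2,\tau_3\colon U\to[M]$ such that:
\begin{enumerate}
\item $\tau_1+\tau_2=2\tau_3$, and the images of the three maps are pairwise disjoint;
\item every fiber of each map has two or four elements;
\item some coloring of $U$ balances all these fibers if and only if $\mathcal C$ is splittable.
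\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $U$ will be triples of linear forms that sum to zero. We write $Z[i]$ for the $i$th coordinate of a triple $Z$, reading $i$ modulo $3$. For $v\in[\nu]$ and $j\in[m]$, with $j$ read modulo $m$, take independent indeterminates $y_{v,j},\alpha_j,\alpha'_j$, and put
\begin{align*}
A_{v,j}&=(y_{v,j},\ y_{v,j+1},\ -y_{v,j}-y_{v,j+1}),\\
B_{v,j}&=(y_{v,j+1},\ y_{v,j},\ -y_{v,j}-y_{v,j+1}),\\
D_j&=(\alpha_j,\ \alpha'_j,\ -\alpha_j-\alpha'_j).
\end{align*}
The set $U$ contains every $B_{v,j}$, and it contains $A_{v,j}$ whenever $v\notin C_j$. When $v\in C_j$, it contains in place of $A_{v,j}$ a \emph{center} $E_{v,j}$ and three \emph{leaves} $E^1_{v,j},E^2_{v,j},E^3_{v,j}$, given for $i\in[3]$ by
\begin{gather*}
E_{v,j}[i]=E^i_{v,j}[i]=-D_j[i+1]-A_{v,j}[i+2],\\
E^i_{v,j}[i+1]=D_j[i+1],\qquad E^i_{v,j}[i+2]=A_{v,j}[i+2].
\end{gather*}
Each of these triples sums to zero.

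Fix $i$. Since $m\ge3$, the forms $E_{v,j}[i]$, $A_{v,j}[i]$ and $D_j[i]$, over all their indices, are pairwise distinct. The fibers of the $i$th coordinate are therefore of three kinds:
\begin{itemize}
\item the pairs $\{E_{v,j},E^i_{v,j}\}$;
\item the pairs formed by $A_{v,j}$ (or by $E^{i+1}_{v,j}$, if $v\in C_j$) together with $B_{v,j-1}$, $B_{v,j+1}$ or $B_{v,j}$, for $i=1,2,3$ respectively;
\item the quadruples $\{E^{i-1}_{v,j}:v\in C_j\}$.
\end{itemize}
Suppose that all the pairs are balanced. The three leaves of each center then have the same color, and consequently so do $B_{v,j-1},B_{v,j},B_{v,j+1}$, for every $v$ and $j$. Thus each $v$ has a sign $\epsilon_v$ such that its elements $A_{v,j}$ and its leaves have color $\epsilon_v$, while its elements $B_{v,j}$ and its centers have color $-\epsilon_v$. Conversely, any choice of signs balances all the pairs in this way. Each quadruple for $C_j$ then has sum $\sum_{v\in C_j}\epsilon_v$. So all fibers can be balanced exactly when $\mathcal C$ is splittable.

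We now substitute integers without merging fibers. This requires that $G\le3|U|^2$ given nonzero linear forms remain nonzero. Assign the indeterminates one at a time. A form excludes at most one value, at the moment when its last indeterminate is assigned, so all values can be chosen in $\{0,\dots,G\}$.

Let $f_1,f_2,f_3\colon U\to\mathbb Z$ be the resulting coordinates, let $W=1+\max_{i,u}|f_i(u)|$, and put
\[
\tau_1=2W+2f_1,\qquad \tau_3=5W-f_3,\qquad \tau_2=8W+2f_2,\qquad M=10W.
\]
The images lie in $(0,4W)$, $(4W,6W)$ and $(6W,10W)$, respectively. Finally, $f_1+f_2+f_3=0$ gives $\tau_1+\tau_2=2\tau_3$.
\end{proof}

We define a gadget $T$ with element set $U$. Let $L=2t$. The slots are $a_r$ and $b_r$ for $r\in[ML]$. Divide $[ML]$ into $M$ consecutive \emph{stretches} of length $L$. For the $p$th stretch, with indices in increasing order, let $S_p$ list the slots $a_r$, let $S'_p$ list the slots $b_r$, and let $Z_p$ list the pairs $a_rb_r$. Writing $U^i_p=\tau_i^{-1}(p)$, we set
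\begin{align*}
\pi_1&=U^1_1S_1\ U^1_2S_2\cdots U^1_MS_M\ \ S'_1\cdots S'_M,\\
\pi_2&=S'_1\cdots S'_M\ \ U^2_1S_1\ U^2_2S_2\cdots U^2_MS_M,\\
\pi_3&=U^3_1Z_1\ U^3_2Z_2\cdots U^3_MZ_M.
\end{align*}

\begin{lemma}\label{lem:gain3}
If $\mathcal C$ is not splittable, then every $2t$-bounded weighting $w$ of $T$ has a slot of positive score.
\end{lemma}

\begin{proof}
For $0\le p\le M$, define
\[
g(p)=\sum_{u\in U}w(u)\bigl(\mathbf 1[\tau_1(u)\le p]+\mathbf 1[\tau_2(u)\le p]-2\cdot\mathbf 1[\tau_3(u)\le p]\bigr).
\]
Then $g(0)=0$ and $g(p)-g(p-1)=w(U^1_p)+w(U^2_p)-2w(U^3_p)$. At most one of these three sets is nonempty. Some fiber is unbalanced by Lemma~\ref{lem:prog}, so $g$ is not identically zero. On the other hand,
\[
\sum_{p=1}^Mg(p)=\sum_{u\in U}w(u)\bigl(2\tau_3(u)-\tau_1(u)-\tau_2(u)\bigr)=0.
\]
We may therefore fix $p$ with $g(p)\ge1$.

By~\eqref{eq:score3}, for $u\ne z$ we have $\kappa(u,z)=\sigma_1+\sigma_2-\sigma_3$, where $\sigma_i$ is $+1$ if $u$ precedes $z$ in $\pi_i$ and $-1$ otherwise. Let $r$ lie in the $p$th stretch. For $r'\ne r$, let $\sigma$ be the sign of $r-r'$, and for $u\in U$ let $\theta_i=2\cdot\mathbf 1[\tau_i(u)\le p]-1$. The three permutations give the following coefficients.
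\[
\begin{array}{c|cc}
u&\kappa(u,a_r)&\kappa(u,b_r)\\\hline
a_{r'}&\sigma&-\sigma\\
b_{r'}&-\sigma&\sigma\\
a_r&0&-1\\
b_r&1&0\\
u\in U&\theta_1+\theta_2-\theta_3&-\theta_3
\end{array}
\]
All slots with other indices cancel when the two columns are added, leaving
\[
\beta(a_r)+\beta(b_r)=2g(p)-w(a_r)+w(b_r).
\]
Sum this identity over the stretch. As $S_p$ and $S'_p$ are intervals of $\pi_1$, the total is
\[
2Lg(p)-w(S_p)+w(S'_p)>2L-4t=0.
\]
Hence some score is positive.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}(a)]
Output the three permutations of $T^{7t}$ with the slots deleted. Since $T$ has $s^{O(1)}t$ items, this takes time $(st)^{O(t)}$.

Suppose that $\varphi$ is satisfiable, and color every copy of $U$ so that all its fibers are balanced. Each output permutation is a concatenation of fibers. These are balanced and have at most four elements, so every prefix sum has absolute value at most $2$.

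Suppose that $\varphi$ is unsatisfiable and that some coloring has discrepancy less than $t$. Extending it by zero on the slots gives a $2t$-bounded weighting of $T^{7t}$. By Lemmas~\ref{lem:gain3} and~\ref{lem:nest}, some slot has score at least $7t$. But~\eqref{eq:score3} writes this score as a combination of four prefix sums with coefficients $2,2,-2,-1$, so it is less than $7t$. This is a contradiction.
\end{proof}

\section{Reduction to rectangles}\label{sec:rect}

Only two permutations are now available, but all their boxes must be controlled. We build a small configuration that encodes $\mathcal C$ provided that its rows and columns are balanced. We then place many copies of it in a frame of slots, which enforces this condition for at least one copy.

For a finite planar set $K$, its \emph{columns} and \emph{rows} are its nonempty intersections with vertical and horizontal lines. The \emph{corner} of a point $q$ is the set of points of $K$ strictly to the left of $q$ and strictly below it.

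\begin{lemma}\label{lem:core}
From $\mathcal C$ one can construct in polynomial time a planar set $K$ of elements and slots, in which every row and every column consists either of two elements or of one slot, with the following properties.
\begin{enumerate}
\item If $\mathcal C$ is not splittable, then every weighting that balances all rows and columns gives positive weight to the corner of some slot.
\item If $\mathcal C$ is splittable, then some weighting balances all rows, all columns and the corners of all slots, and gives every corner a weight in $[-5,5]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in[\nu]$, consider the following step function on $[0,4m+1]$. For each $j$ with $v\in C_j$, it equals $2\nu+3$ on $[4j-3,4j-2]$ and $0$ on $[4j-1,4j]$. Elsewhere it equals $2v+1$. Join consecutive horizontal pieces of its graph, which we call \emph{steps}, by vertical edges. Close the curve with a horizontal \emph{base} at height $2v$ and two vertical edges at its ends. This gives a self-crossing polygon $\Gamma_v$.

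Shift every edge perpendicularly by less than $1/4$, adjusting the adjacent edges, so that no two edges in the whole family are collinear. The elements of $K$ are the vertices of the polygons; crossings are not vertices. For each $j$, add slots $z_j^+$ and $z_j^-$ at $(4j-\frac52,2\nu+2)$ and $(4j-\frac12,1)$. Shift the slots vertically by less than $1/4$ to make their heights distinct. The rows and columns now have the stated form.

A weighting balances all rows and columns exactly when it vanishes on the slots and alternates along each polygon. Let $\epsilon_v$ be the weight of the left end of the base of $\Gamma_v$. These signs may be chosen freely, and the left end of every step of $\Gamma_v$ has weight $-\epsilon_v$.

A horizontal edge contributes to the corner of $q$ only if it is below $q$ and exactly one of its ends is strictly to the left of $q$. In $\Gamma_v$, the latter condition holds either for no horizontal edge, or for the base and exactly one step. In the second case $\Gamma_v$ contributes
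\[
\epsilon_v\bigl(\mathbf 1[\text{the base is below }q]-\mathbf 1[\text{that step is below }q]\bigr).
\]
Thus the corner of $z_j^\pm$ has weight $\pm\sum_{v\in C_j}\epsilon_v$. This proves both items, apart from the bound $5$.

For that bound, suppose that $\Gamma_v$ makes a nonzero contribution. Then either the height of $q$ is within $1/4$ of $[2v,2v+1]$, or its abscissa is within $1/4$ of $[4j-3,4j]$ for some $j$ with $v\in C_j$. The first alternative holds for at most one $v$, and the second for at most four.
\end{proof}

Let $\ell$ be the total number of rows and columns of $K$, and now put $L=5t+1$ and $F=7t(\ell+1)L$. Divide $[F]$ into $7t$ consecutive \emph{windows}, and each window into $\ell+1$ consecutive \emph{stretches} of length $L$. In each window, \emph{mark} the last index of each of the first $\ell$ stretches.

Every window receives its own copy of $K$. To its marked indices, in increasing order, assign first the columns of this copy from right to left, and then its rows from bottom to top. Let $X_r$ be the column and $Y_r$ the row assigned to $r$, each being empty if there is none. Add \emph{frame slots} $a_r,b_r,c_r,d_r$ for $r\in[F]$, and one more frame slot $e$. The gadget $T$ of this section is given by
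\begin{align*}
\pi_1&=(X_Fb_Fa_F)\cdots(X_1b_1a_1)\ \ (c_1d_1)\cdots(c_Fd_F)\ \ e,\\
\pi_2&=(c_1a_1Y_1)\cdots(c_Fa_FY_F)\ \ (b_Fd_F)\cdots(b_1d_1)\ \ e.
\end{align*}
In the plane, the slots $a_r,b_r,c_r,d_r$ form the southwest, northwest, southeast and northeast sides of a diamond. The copies of $K$ lie just inside its southwest side.

\begin{lemma}\label{lem:gain2}
If $\mathcal C$ is not splittable, then every $t$-bounded weighting $w$ of $T$ has a slot of positive score.
\end{lemma}

\begin{proof}
Suppose that no score is positive. In arithmetic expressions, the name of a frame slot stands for its weight. Put $\xi_r=w(X_r)$, $\eta_r=w(Y_r)$, $\lambda(z)=w(P_1(z))$ and $\mu(z)=w(P_2(z))$.

For an interval $I\subseteq[F]$, each of the sets $\{b_r:r\in I\}$, $\{c_r:r\in I\}$ and $\{d_r:r\in I\}$ is a box: intersect the interval that it spans in $\pi_2$ with the part of $\pi_1$ up to $a_1$, or with the part after $a_1$. Hence
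\begin{equation}\label{eq:bounded}
\Bigl|\sum_{r\in I}b_r\Bigr|<t,\qquad\Bigl|\sum_{r\in I}c_r\Bigr|<t,\qquad\Bigl|\sum_{r\in I}d_r\Bigr|<t.
\end{equation}

\emph{Step 1: the frame scores vanish in some window.}
An item of $X_r\cap Y_{r'}$ has $r<r'$, and it follows that $P_1(a_r)\cap P_2(a_r)=\emptyset$. Also, $P_1(b_r)\subseteq P_2(b_r)$ and $P_2(c_r)\subseteq P_1(c_r)$, while $P_1(d_r)\cup P_2(d_r)$ consists of all items except $d_r$ and $e$. Since $\beta(e)$ is the total weight of the items other than $e$, formula~\eqref{eq:score2} gives
\begin{equation}\label{eq:frame}
\begin{aligned}
\beta(a_r)&=-\lambda(a_r)-\mu(a_r),\\
\beta(b_r)&=2\lambda(b_r)-\mu(b_r),\\
\beta(c_r)&=2\mu(c_r)-\lambda(c_r),\\
\beta(d_r)&=2\lambda(d_r)+2\mu(d_r)+3d_r-3\beta(e).
\end{aligned}
\end{equation}
We have $\lambda(a_r)-\lambda(b_r)=\mu(d_r)-\mu(b_r)=b_r$ and $\mu(a_r)-\mu(c_r)=\lambda(d_r)-\lambda(c_r)=c_r$. Therefore
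\[
4\beta(a_r)+2\beta(b_r)+2\beta(c_r)+\beta(d_r)+3\beta(e)=3d_r-2b_r-2c_r.
\]
By~\eqref{eq:bounded}, the sum of the right-hand side over $r\in[F]$ exceeds $-7t$. All scores are nonpositive integers, so fewer than $7t$ indices $r$ have a nonzero score at one of $a_r,b_r,c_r,d_r$. Fix a window $\{r_0,\dots,r_1\}$ with no such index.

\emph{Step 2: all rows and columns in this window are balanced.}
When $r$ increases to $r+1$, the values of $\lambda$ and $\mu$ change as follows.
\[
\begin{array}{c|cc}
&\text{change of }\lambda&\text{change of }\mu\\\hline
a&-(a_{r+1}+\xi_r+b_r)&a_r+\eta_r+c_{r+1}\\
b&-(b_{r+1}+a_{r+1}+\xi_r)&-(b_{r+1}+d_{r+1})\\
c&c_r+d_r&c_r+a_r+\eta_r\\
d&d_r+c_{r+1}&-(d_{r+1}+b_r)
\end{array}
\]
Taking differences in~\eqref{eq:frame}, we obtain for $r_0\le r<r_1$ that
\begin{align}
a_{r+1}-a_r+\xi_r-\eta_r&=c_{r+1}-b_r,\label{eq:a}\\
d_{r+1}&=b_{r+1}+2a_{r+1}+2\xi_r,\label{eq:b}\\
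d_r&=c_r+2a_r+2\eta_r,\label{eq:c}\\
d_{r+1}-d_r&=2(b_r-c_{r+1}).\label{eq:d}
\end{align}
Subtracting~\eqref{eq:c} from~\eqref{eq:b}, and using~\eqref{eq:a} and~\eqref{eq:d}, gives $4b_r+c_r=b_{r+1}+4c_{r+1}$. Put $u_r=4b_r+c_r$. Comparing~\eqref{eq:b} at $r$ with~\eqref{eq:c} at $r+1$ now gives
\begin{equation}\label{eq:u}
u_{r+1}-u_r=3(b_{r+1}-c_{r+1})=6(\eta_{r+1}-\xi_r)\qquad(r_0\le r\le r_1-2).
\end{equation}
The first $5t$ indices of each stretch are unmarked, so the integer $u_r$ is constant on them. Its sum over them has absolute value less than $5t$ by~\eqref{eq:bounded}, so the constant is zero. If $r$ is marked, then~\eqref{eq:u} yields
\[
0=u_{r+1}-u_{r-1}=6(\eta_r-\xi_r).
\]
One of $X_r,Y_r$ is empty, and hence $\xi_r=\eta_r=0$.

\emph{Step 3: the frame weights vanish for $r_0<r<r_1$.}
For these indices, \eqref{eq:u} now shows that $u_r=0$ and $b_r=c_r$, so $b_r=c_r=0$. By~\eqref{eq:d}, the weight $d_r$ is constant on them. There are more than $t$ such indices, so $d_r=0$ by~\eqref{eq:bounded}. Then $a_r=0$ by~\eqref{eq:c}.

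\emph{Step 4: a positive score.}
Let $K'$ be the copy of $K$ in this window. By Step~2 and Lemma~\ref{lem:core}, it has a slot $z$ whose corner in $K'$ has weight $\gamma>0$. Compare $z$ with $a=a_{r_0+1}$. In either permutation, every item between them belongs to $K'$ or is one of the frame slots of Step~3, as is $a$ itself. So the items outside $K'$ contribute equally to $\beta(z)$ and $\beta(a)$. Since all rows and columns of $K'$ are balanced, its items contribute $3\gamma$ to $\beta(z)$ and $0$ to $\beta(a)$. As $\beta(a)=0$, we get $\beta(z)=3\gamma>0$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}(b)]
Output the elements of $T^{3t}$, each placed at its pair of ranks. Since $T$ has $s^{O(1)}t^2$ items, this takes time $(st)^{O(t)}$.

Suppose that $\varphi$ is unsatisfiable and that some coloring has rectangle discrepancy less than $t$. Its extension by zero to the slots is $t$-bounded. By Lemmas~\ref{lem:gain2} and~\ref{lem:nest}, some slot has score at least $3t$. However, \eqref{eq:score2} is the weight of the southwest quadrant of that slot minus the weights of its northwest and southeast quadrants. It is thus less than $3t$, a contradiction.

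Suppose now that $\varphi$ is satisfiable. Give every copy of $K$ the weighting in the second item of Lemma~\ref{lem:core}, and give all frame slots weight zero. Say that a prefix \emph{cuts} a set if it contains some but not all of it. We need two facts about $T$:
\begin{enumerate}
\item[(i)] if prefixes $Q_1$ of $\pi_1$ and $Q_2$ of $\pi_2$ cut no column and no row, respectively, then $|w(Q_1\cap Q_2)|\le5$;
\item[(ii)] $w(P_1(z)\cap P_2(z))=0$ for every slot $z$.
\end{enumerate}
For (i), a copy of $K$ that is not cut by both prefixes meets $Q_1\cap Q_2$ in a union of rows or a union of columns, and contributes zero. At most one copy is cut by both, and it meets $Q_1\cap Q_2$ in a corner. For (ii), the two prefixes of a frame slot $z$ are disjoint, or one of them contains all copies of $K$. If $z$ lies in a copy of $K$, then only that copy can be cut, and it contributes the balanced corner of $z$.

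In $T^h$ with its slots deleted, both permutations are concatenations of balanced pairs. So the total weight is zero and all prefix weights lie in $[-1,1]$. We prove by induction on $h$ that $|w(Q_1\cap Q_2)|\le7$ for all prefixes $Q_1$ of $\pi_1$ and $Q_2$ of $\pi_2$ in $T^h$. This is clear for $h=0$.

If $Q_1$ and $Q_2$ cut the same copy of $T^{h-1}$, then the items outside this copy contribute zero by (ii), and induction applies. Otherwise, view $\pi_1$ as a concatenation of copies of $T^{h-1}$ and two-element columns of the outer gadget. If $Q_1$ cuts one of these blocks, remove that block from $Q_1$. The intersection loses nothing, a single element, or a prefix of a copy of $T^{h-1}$, so its weight changes by at most $1$. Do the same for $Q_2$, with rows in place of columns. Now (i) applies, giving the bound $5+1+1$.

The indicator of a box is a signed sum of four indicators of such intersections. The rectangle discrepancy is therefore at most $28$.
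\end{proof}

\section{Reduction to more permutations}\label{sec:many}

In Section~\ref{sec:three}, each unit of discrepancy costs a polynomial factor in size. With more permutations, the same cost yields $\Omega(\sqrt{\log s})$ units. The argument uses the orthogonality of Haar functions, as in Roth's method~\cite{Roth}. Franks~\cite{Franks} used a related martingale argument to bound the root-mean-squared discrepancy of permutations.

\begin{proof}[\bf Proof of Theorem~\ref{thm:many}]
Add to $\mathcal C$ fewer than $m$ disjoint sets on new elements so that $m=2^q$, and replace $\rho$ by $\rho/2$. Then $q=\Theta(\log s)$. Each set meets fewer than $4\Delta$ others, so we can greedily partition $\mathcal C$ into $4\Delta$ \emph{classes} of pairwise disjoint sets. Put $k=12\Delta$, and let $h\ge1$ be a parameter.

A dyadic interval of \emph{depth} $d$ is an interval $[i2^{-d},(i+1)2^{-d})\subseteq[0,1)$ with $i$ an integer. For every dyadic interval of depth $d<(2h-1)q$, take a fresh copy of $\mathcal C$, and attach its $2^q$ sets bijectively to the subintervals of depth $d+q$. Every dyadic interval $J$ with depth in $[q,2hq)$ then has exactly one attached set $C_J$. Finally, give every element a new \emph{twin}. There are $n\le8m^{2h}$ elements in total.

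Each class defines three permutations. They begin with the sets $C_J$ of that class, as consecutive blocks sorted by the left endpoint, the midpoint and the right endpoint of $J$, respectively. Next come the twins of these sets, again as blocks. Last come all remaining elements, each adjacent to its twin.

If $\varphi$ is satisfiable, balance all the sets $C_J$ and give twins opposite colors. Every permutation is then a concatenation of balanced blocks of size at most four, so the discrepancy is at most $2$.

Suppose that $\varphi$ is unsatisfiable, and let $x$ be a coloring of discrepancy $D$. For $J=[a,b)$, put
\[
\psi_J(y)=\mathbf 1[a\le y]-2\cdot\mathbf 1[(a+b)/2\le y]+\mathbf 1[b\le y].
\]
This function is $1$ on the left half of $J$, $-1$ on the right half, and $0$ elsewhere. Let $\Phi=\sum_Jx(C_J)\psi_J$. For fixed $y$, the contribution of one class to $\Phi(y)$ is a combination of three prefix sums with coefficients $1,-2,1$. Hence $|\Phi(y)|\le16\Delta D$.

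Let $I$ have depth $2qi$, where $0\le i<h$. Let $\Phi_I$ be the sum of the terms of $\Phi$ for which $J\subseteq I$ and $J$ has depth less than $2q(i+1)$. Take $y$ uniformly in $I$, so that $\mathbb E\,\Phi_I=0$. At each of the last $q$ depths involved, the sets attached inside $I$ form complete copies of $\mathcal C$. At least a $\rho$ fraction of them are unbalanced, and orthogonality gives
\[
\mathbb E\,\Phi_I^2=\sum_Jx(C_J)^2\,\frac{|J|}{|I|}\ge\rho q,
\]
where $J$ runs over the terms of $\Phi_I$. Grouped by depth, these terms form at most $2q$ martingale differences bounded by $4$. Integrating Azuma's tail bound gives $\mathbb E\,\Phi_I^4=O(q^2)$. By H\"older's inequality,
\[
\max_{I}\Phi_I\ \ge\ \tfrac12\,\mathbb E|\Phi_I|\ \ge\ \frac{(\mathbb E\,\Phi_I^2)^{3/2}}{2(\mathbb E\,\Phi_I^4)^{1/2}}\ \ge\ c_0\sqrt q
\]
for a constant $c_0>0$.

The function $\Phi_I$ is constant on dyadic intervals of depth $2q(i+1)$. Starting with $I_0=[0,1)$, we can thus choose $I_{i+1}\subseteq I_i$ of that depth on which $\Phi_{I_i}\ge c_0\sqrt q$. On $I_h$ we have $\Phi=\sum_{i<h}\Phi_{I_i}\ge c_0h\sqrt q$. Consequently $D=\Omega(h\sqrt q)$.

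For $h=1$, the reduction is polynomial and $D=\Omega(\sqrt{\log n})$. For $h=\lceil\sqrt s\,\rceil$, it takes time $2^{O(\sqrt s\log s)}$. In this case $\log n=\Theta(hq)$ and $\log\log n=\Theta(q)$, so $D=\Omega(\log n/\sqrt{\log\log n})$. Both claims follow for a sufficiently small $c$.
\end{proof}

\section{The exact approximation threshold is an open problem}\label{sec:open}

Under ETH, the best polynomial-time approximation ratio for three permutations lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$. We do not know whether a ratio $o(\log n)$ is attainable. Nor do we know whether Theorem~\ref{thm:many} holds with $k=3$.

For rectangles the remaining gap is larger. Our lower bound is almost logarithmic, whereas the worst-case discrepancy has order $\log^{3/2}n$. It remains to decide whether constant rectangle discrepancy is hard to distinguish from discrepancy $(\log n)^{3/2-\varepsilon}$.

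\end{document}
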